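# Fluctuation Theorem and Large Deviations for Smooth Surface Diffeomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the large deviations of empirical measures under Riemannian area for $C^\infty$ diffeomorphisms of closed surfaces, assuming no uniform hyperbolicity, specification or Gibbs property. For every such map, and every ergodic measure not carried by a periodic saddle orbit, the probability of observing that measure has an exact exponential rate. The rate is the lower semicontinuous envelope of the defect in Ruelle's inequality. If the map is transitive and its continua of zero entropy are negligible, for instance if it is expansive, then the full Large Deviation Principle holds. For reversible maps this yields the Fluctuation Theorem and Fluctuation Relation for the phase space contraction rate. Homoclinic tangencies of any order are allowed.

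## 0. Introduction

The Fluctuation Theorem (FT) for a smooth dynamical system is a Large Deviation Principle (LDP) for its phase space contraction rate. For a reversible system, the rate function has a symmetry called the Fluctuation Relation (FR). The relation was found numerically in [ECM] and proved by Gallavotti and Cohen [GC] for transitive Anosov diffeomorphisms. Few models of physical interest are Anosov, so a basic problem is to find out how much hyperbolicity the theorem needs.

Maes and Verbitskiy [MV], and later Cuneo, Jakšić, Pillet and Shirikyan [CJPS], replaced the Anosov condition by expansiveness and specification. The latter authors treat all weak Gibbs measures and leave the weakening of these two hypotheses as an open direction. For a smooth system started from Riemannian volume, however, the weak Gibbs property is itself a strong restriction. A single tangency between invariant manifolds of saddles destroys it (Example 4.1). Here we dispense with all three assumptions in dimension two.

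Throughout, $\varphi$ is a $C^\infty$ diffeomorphism of a closed connected Riemannian surface $M$ with normalized area $m$. We write $\mathcal P(M)\supset\mathcal P_\varphi(M)\supset\mathcal E_\varphi(M)$ for the sets of probability, invariant and ergodic measures, and set
$$\mu_n^x=\frac1n\sum_{j=0}^{n-1}\delta_{\varphi^jx},\qquad \sigma=-\log|\det D\varphi|,\qquad S_n\sigma=\sum_{j=0}^{n-1}\sigma\circ\varphi^j .$$

An ergodic measure $Q$ has an entropy $h(Q)$ and Lyapunov exponents $\lambda^-(Q)\le\lambda^+(Q)$. Let $\chi^+(Q)$ be the sum of the positive exponents and $-\chi^-(Q)$ the sum of the negative ones. Then $\langle\sigma,Q\rangle=\chi^-(Q)-\chi^+(Q)$, and Ruelle's inequality reads
$$\Delta(Q):=\chi^+(Q)-h(Q)\ge0 .$$
For $Q\in\mathcal P(M)$, with $\mathcal V$ ranging over the open neighborhoods of $Q$, define
$$\mathbb I(Q)=\sup_{\mathcal V}\ \inf\{\Delta(Q'):Q'\in\mathcal V\cap\mathcal E_\varphi(M)\},\tag{0.1}$$
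$$\underline{\mathbb I}(Q)=\sup_{\mathcal V}\liminf_{n\to\infty}\frac{-\log m\{\mu_n^\cdot\in\mathcal V\}}n,\qquad \overline{\mathbb I}(Q)=\sup_{\mathcal V}\limsup_{n\to\infty}\frac{-\log m\{\mu_n^\cdot\in\mathcal V\}}n .$$
We say that the *local LDP holds at* $Q$ if $\underline{\mathbb I}(Q)=\overline{\mathbb I}(Q)=\mathbb I(Q)$. A *reversal* is a $C^1$ involution $\theta$ of $M$ with $\theta\varphi\theta=\varphi^{-1}$. We write $\widehat Q=Q\circ\theta$.

The first result needs no chaoticity assumption.

**Theorem A.** *For every $C^\infty$ diffeomorphism of $M$, the following hold.*

**Large deviations.** *The local LDP holds at every ergodic measure that is not carried by a periodic saddle orbit. If $\varphi$ is topologically transitive, it also holds at every invariant measure almost all of whose ergodic components have positive entropy.*

**Fluctuation relation.** *If $\varphi$ has a reversal, then for all $Q\in\mathcal P(M)$,*
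$$\mathbb I(\widehat Q)=\mathbb I(Q)+\langle\sigma,Q\rangle.\tag{0.2}$$

For the global statement we use a notion of de Carvalho and Paternain [CP]. A continuum, not necessarily invariant, *carries zero entropy* if its Bowen entropy, defined by counting separated subsets, vanishes for both $\varphi$ and $\varphi^{-1}$. Let $\mathcal N$ be the union of all continua that carry zero entropy and are not single points. Our hypothesis is:

**(N)** *Every invariant measure vanishes on $\mathcal N$.*

**Theorem B.** *Let $\varphi$ be topologically transitive and satisfy* (N).

**Large deviations.** *The function $\mathbb I$ is convex and is finite exactly on $\mathcal P_\varphi(M)$. Under $m$, the empirical measures satisfy the LDP with rate function $\mathbb I$.*

**Fluctuation theorem.** *Under $m$, the sequence $n^{-1}S_n\sigma$ satisfies the LDP with the convex rate function $I(s)=\inf\{\mathbb I(Q):\langle\sigma,Q\rangle=s\}$. For every $\alpha\in\mathbb R$,*
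$$e(\alpha):=\lim_{n\to\infty}\frac1n\log\int e^{-\alpha S_n\sigma}dm=\sup_{Q\in\mathcal E_\varphi(M)}\big(h(Q)-(1-\alpha)\chi^+(Q)-\alpha\chi^-(Q)\big).\tag{0.3}$$

**Fluctuation relations.** *If $\varphi$ has a reversal, then* (0.2) *holds, $I(-s)=I(s)+s$ for all $s$, and $e(\alpha)=e(1-\alpha)$ for all $\alpha$.*

**Example 0.1 (Expansive maps).** A map is continuum-wise expansive if, for some $\epsilon>0$, every nondegenerate continuum has an iterate of diameter greater than $\epsilon$. Then $\mathcal N=\varnothing$ by [CP, Theorem 3], so Theorem B covers all transitive maps of this kind. Expansive homeomorphisms of closed surfaces are conjugate to Anosov or pseudo-Anosov maps [Hi, Le], and hence are transitive. Thus *Theorem B holds for every expansive $C^\infty$ surface diffeomorphism*. Such maps can have tangencies [En].

**Example 0.2 (Non-uniform hyperbolicity).** The conclusions of Theorem B also hold if $\varphi$ is transitive, no ergodic measure has a zero exponent, and each of the four branches of every saddle contains a transverse homoclinic point (Remark 2.2). Other intersections may be tangential, and no uniform bound on the exponents is needed.

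**Remark 0.3 (Earlier work).** For uniformly hyperbolic systems the LDP is due to Orey and Pelikan [OP], Kifer [Ki] and Young [You]. Young also proved the lower bound at ergodic measures without hyperbolicity, so the difficulty lies in the upper bound. Upper bounds are known under non-uniform expansion or partial hyperbolicity [AP, CYZ]. Exact rates near the mean are known for Young towers [MN, RY]. For general $C^\infty$ surface diffeomorphisms, Burguet [Bu] described area-typical orbits with a positive exponent, and Buzzi, Crovisier and Sarig [BCS3] obtained large deviation estimates near the mean for measures of maximal entropy.

The closest result is that of Chung, Rivera-Letelier and Takahasi [CRT]; see also [TT]. They prove the full LDP for topologically exact interval maps with non-flat critical points, again with a regularized Ruelle defect as rate function. Theorem B is a two-dimensional counterpart of their theorem. We know of no earlier result that gives exact rates under area for arbitrary smooth surface diffeomorphisms.

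**Remark 0.4 (Scope).** Theorem A can fail at a periodic saddle, and its analogue is false in dimension four. Condition (N) cannot be omitted from Theorem B, although our counterexample has zero topological entropy. These facts are proved in Section 4. Our reference measure is always area. We do not assume that an SRB measure exists, and we make no claim about deviations under one.

**Remark 0.5 (Method).** We show that a fluctuation occurring once, on a set of area $e^{-cn}$, can be repeated indefinitely at nearly the same cost. Pulling back curves from time $n$ spreads this set along curves of definite size at time $0$. Any curve that crosses them topologically then sees the fluctuation with nearly the same probability. No estimate of crossing angles is needed, which is why tangencies do no harm.

Several ingredients have earlier sources. Proving the upper bound by constructing invariant sets follows [CRT]. Small rectangles bounded by invariant manifolds are used as in [CP, BCS1]. Lemma 1.7 adapts Yomdin's method [Yom], and Lemma 1.8 is related to the dynamical Sard lemma of [BCS1]. The projective lift is used as in [BCS2, Bu]. Relation (0.2) is the analogue of the FR for empirical measures in [CJPS].

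Section 1 develops the geometric tools. Section 2 states the main technical theorem and deduces Theorems A and B from it. Section 3 proves that theorem, and Section 4 examines the hypotheses.

## 1. Preliminaries

### 1.1 Conventions

We may assume that $M$ has diameter at most $1$ and is isometrically embedded in a Euclidean space, where derivatives of curves are taken. Let $L\ge2$ bound $\|D\varphi^{\pm1}\|$. We equip $\mathcal P(M)$ with the Kantorovich distance $d_1$, whose open balls $B(Q,\epsilon)$ are convex. Bowen balls are denoted by $B_n(x,\epsilon)$. A *path* is a continuous map from a compact interval to $M$, and a *curve* is a $C^\infty$ path.

For every Borel set $E$,
$$m(E)=\int_{\varphi^nE}e^{S_n\sigma\circ\varphi^{-n}}dm\le\sup_Ee^{S_n\sigma}.\tag{1.1}$$

We use Yomdin's theorem [Yom] in the following form. For every curve $\gamma$ and every $\eta>0$ there are $\delta>0$ and $C$ such that
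$$\int_{\gamma^{-1}B_N(x,2\delta)}|(\varphi^N\gamma)'|\le Ce^{\eta N}\qquad(x\in M,\ N\ge1).\tag{1.2}$$

### 1.2 Trapped points

Two saddle orbits are homoclinically related if the unstable manifold of each meets the stable manifold of the other transversally. By a *class* we mean an equivalence class containing more than one orbit. Every class contains the periodic orbits of a horseshoe.

For a saddle orbit $O$, fix compact local stable and unstable manifolds that are forward and backward invariant, respectively. Put
$$\Gamma^s(O,k)=\varphi^{-k}W^s_{\rm loc}(O),\qquad\Gamma^u(O,k)=\varphi^kW^u_{\rm loc}(O),\qquad\Gamma(O,k)=\Gamma^s(O,k)\cup\Gamma^u(O,k).$$

**Definition 1.1.** A point $x$ is *trapped by* $O$ if, for every $\epsilon>0$, there are an integer $k$ and a neighborhood of $x$ such that every path meeting this neighborhood and avoiding $\Gamma(O,k)$ has diameter less than $\epsilon$. For a class $\mathcal H$, let $\mathcal T(\mathcal H)$ be the set of points trapped by every $O\in\mathcal H$.

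Let $\mathcal K(O)$ be the family of continua that, for every $k$, are Hausdorff limits of paths avoiding $\Gamma(O,k)$. This family is closed. It is invariant because $\varphi^{\pm1}\Gamma(O,k)\subset\Gamma(O,k+1)$. By compactness, a point fails to be trapped by $O$ exactly when it lies in a nondegenerate member of $\mathcal K(O)$. Since $\mathcal H$ is countable, $\mathcal T(\mathcal H)$ is an invariant Borel set.

**Lemma 1.2.** *Let $Q$ be ergodic and non-atomic, with $\lambda^-(Q)<0<\lambda^+(Q)$. Then $Q(\mathcal T(\mathcal H))=1$ for some class $\mathcal H$.*

*Proof.* We use the following consequence of Pesin theory and Katok's closing lemma ([CP, Lemmas 5 and 6]; see also [BCS1]). There are a set of positive measure and a family of saddles such that:

- in a common chart, every local stable manifold of the family crosses every local unstable manifold of the family transversally;
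- each point of the set lies in arbitrarily small open discs bounded by two stable and two unstable arcs of these local manifolds.

These saddles belong to one class $\mathcal H$. Let $O\in\mathcal H$. By the inclination lemma, each boundary arc, slightly prolonged, is a $C^1$ limit of arcs of $W^s(O)$ or $W^u(O)$. The corners are transverse, so each point of the set also lies in arbitrarily small open discs with boundary in some $\Gamma(O,k)$. A path that meets such a disc and avoids $\Gamma(O,k)$ stays inside it. Hence $Q(\mathcal T(\mathcal H))>0$, and ergodicity gives the result. ∎

**Lemma 1.3.** *If $\varphi$ is transitive and has positive topological entropy, then there is exactly one class $\mathcal H$, and $M\setminus\mathcal N\subset\mathcal T(\mathcal H)$.*

*Proof.* By Ruelle's inequality, Lemma 1.2 applies to every ergodic measure of positive entropy. So a class exists. It is unique by [BCS1, Theorem 1, (2) and (5)].

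Let $O\in\mathcal H$, and suppose that some $K\in\mathcal K(O)$ has positive entropy for $\varphi$ or $\varphi^{-1}$. By [CP, Lemma 4], there is an ergodic measure of positive entropy for which almost every point lies in a nondegenerate Hausdorff limit of iterates of $K$. These limits belong to $\mathcal K(O)$, which contradicts Lemma 1.2. Thus every member of $\mathcal K(O)$ carries zero entropy. ∎

### 1.3 A horseshoe

Fix a class $\mathcal H$. A *rectangle* $R$ is a smoothly embedded square. A path in $R$ is *horizontal* if it joins the left and right sides, and *vertical* if it joins the top and bottom. Every horizontal path meets every vertical path.

**Lemma 1.4.** *There are distinct orbits $O_1,O_2,O_3\in\mathcal H$, a rectangle $R$, an iterate $g=\varphi^\tau$ and disjoint compact sets $V_0,V_1\subset R$ with the following properties.*

1. *For $i=0,1$, every horizontal path has a subpath in $V_i$ whose image under $g$ is horizontal.*
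2. *The diameter of $\bigcap_{|j|\le l}g^{-j}V_{w_j}$ tends to $0$ as $l\to\infty$, uniformly in $w\in\{0,1\}^{\mathbb Z}$.*
3. *$W^u(O_3)$ contains a horizontal curve with nonvanishing derivative. For large $k$, both $\Gamma^s(O_1,k)$ and $\Gamma^s(O_2,k)$ contain vertical paths.*
4. *For each large $k$ there is $T$ such that the following holds. If a path joins $\Gamma^s(O_1,k)$ to $\Gamma^s(O_2,k)$ and avoids $\Gamma^u(O_2,k)$ except possibly at its endpoints, then its image under some $\varphi^t$, $0\le t\le T$, has a horizontal subpath. The same holds with $s$ and $u$ exchanged, $\varphi^{-t}$ in place of $\varphi^t$, and "vertical" in place of "horizontal".*

*Proof.* Take five periodic points of a horseshoe of $\mathcal H$, on distinct orbits, so close together that their local stable and unstable manifolds form a transverse grid. At most four of the points lie on an outermost arc of the grid. Let $p$ be a remaining point, and let $O_1$ be its orbit. Let $O_2$ and $O_3$ be the orbits of two of the others.

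Each unstable branch of $p$ crosses the stable manifold of another of the five points. Apply the inclination lemma to an iterate that fixes the five points and their branches. It shows that each unstable branch of $p$ meets $W^s(O_2)$ transversally and accumulates, in the $C^1$ sense, on every compact arc of $W^u(p)$. The symmetric statement holds for the stable branches.

The Birkhoff–Smale construction at $p$ [PT, Chapter 2] gives $R,g,V_0,V_1$ satisfying (1) and (2). In that construction, $W^u(p)$ and $W^s(p)$ cross $R$ horizontally and vertically, transversally to its boundary and away from the other two sides. The inclination lemma then gives (3).

For (4), take a compact arc of $W^u(p)$ containing $p$ and, on each side of $p$, such a horizontal crossing of $R$. Both stable branches of $p$ meet $W^u(O_2)$ transversally. So for large $k$, the set $\Gamma^u(O_2,k)$ contains two arcs $C^1$-close to this arc, one on each side. They are the long sides of a thin closed tube that contains $p$ in its interior and is disjoint from $O_2$. A path in the tube from a small neighborhood of $p$ to either short side has a horizontal subpath.

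Now take a path as in (4). For some $t\le T(k)$, its image under $\varphi^t$ starts in that neighborhood of $p$ and ends near $O_2$, outside the tube. Since $\Gamma^u(O_2,k)$ is backward invariant, the image cannot leave the tube through a long side. It therefore leaves through a short side. The last assertion follows by symmetry. ∎

We fix these objects. Choose $\Lambda\ge2$ bounding $\|Dg^{\pm1}\|$, and so large that $\Lambda^{-1}$ is at most the distance between $V_0$ and $V_1$ and at most the distance between the left and right sides of $R$.

### 1.4 Chains

For large $k$ and $i=1,2$, write $\Gamma_i^{s/u}=\Gamma^{s/u}(O_i,k)$, $\Gamma_i=\Gamma(O_i,k)$ and $\Gamma^{s/u}=\Gamma_1^{s/u}\cup\Gamma_2^{s/u}$. Each of $\Gamma^s$ and $\Gamma^u$ is a finite union of disjoint smooth compact arcs.

A *piece* is the image of a path that, except possibly at its endpoints, avoids $\Gamma_1$ or avoids $\Gamma_2$. An *$l$-chain* is a connected union of at most $l$ pieces.

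**Lemma 1.5.** *Let the path $\gamma$ meet both $\Gamma_1^s$ and $\Gamma_2^s$, and avoid $\Gamma^u$ except possibly at its endpoints. For every $n$, its domain can be divided into finitely many compact intervals $J$ such that:*

- *$\varphi^n\gamma(J)$ meets both $\Gamma_1^s$ and $\Gamma_2^s$;*
- *$\varphi^j\gamma(J)$ is a $3$-chain for $0\le j\le n$.*

*The same holds for $\varphi^{-1}$, with $s$ and $u$ exchanged.*

*Proof.* The sets $F_i=(\varphi^n\gamma)^{-1}\Gamma_i^s$ are compact, disjoint and nonempty. Let $t_0$ be the first point of $F_1\cup F_2$. Given $t_a$ in one of the two sets, let $t_{a+1}$ be the next point of the other. This produces a finite sequence $t_0<\dots<t_l$ with $l\ge1$.

Each open interval of the resulting subdivision avoids some $F_i$. Since $\Gamma_i^s$ is forward invariant and $\Gamma_i^u$ is backward invariant, its image under $\varphi^j\gamma$ avoids $\Gamma_i$ for $0\le j\le n$. Take the intervals $[t_a,t_{a+1}]$, and attach the two leftover end intervals to their neighbors. ∎

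**Lemma 1.6.** *Let $Q(\mathcal T(\mathcal H))=1$ and $\epsilon,\alpha>0$. There is an open set $\Omega$ with $Q(\Omega)>1-\alpha$ such that, for all large $k$, every $6$-chain meeting $\Omega$ has diameter less than $\epsilon$.*

*Proof.* Let $x\in\mathcal T(\mathcal H)$. By Definition 1.1, there are open balls $G_0\supset\dots\supset G_6$ centered at $x$, with $\operatorname{diam}G_0<\epsilon$, such that for large $k$ every piece meeting $G_{j+1}$ lies in $G_j$. A $6$-chain meeting $G_6$ then lies in $G_0$. Let $\Omega$ be a finite union of such balls $G_6$ with measure greater than $1-\alpha$. ∎

### 1.5 Complexity of curves

Given $r\ge2$, define the *complexity* of a curve $\gamma:J\to M$ by
$$\kappa(\gamma)=\max\Big(1,\ |J|\max_{1\le i\le r}\|D^i\gamma\|_\infty^{1/i}\Big).$$
It is invariant under affine reparametrization, and
$$|\gamma'|\le\frac{\kappa(\gamma)}{|J|},\qquad\kappa(\gamma|_{J'})\le\max\Big(1,\kappa(\gamma)\frac{|J'|}{|J|}\Big)\quad\text{for }J'\subset J.\tag{1.3}$$

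The next lemma says that complexity grows slowly as long as the curve is small most of the time.

**Lemma 1.7.** *For every $\eta>0$ and every sufficiently large $r$, there are $\epsilon_0>0$ and $C_0\ge1$ such that, for every curve $\gamma$ and every $n$,*
$$\kappa(\varphi^n\gamma)\le C_0^{1+b}e^{\eta n}\kappa(\gamma),\qquad b=\#\{1\le j\le n:\operatorname{diam}\varphi^j\gamma\ge\epsilon_0\}.$$
*The same holds for $\varphi^{-1}$.*

*Proof.* Assume $J=[0,1]$. On an interval of length $\ell$, the Landau–Kolmogorov inequality gives
$$\|D^iu\|_\infty\le c_r\big(\ell^{-i}\operatorname{diam}u+\ell^{r-i}\|D^ru\|_\infty\big),\qquad1\le i\le r,\tag{1.4}$$
with $c_r\ge1$. Take $r$ with $L^{1/r}\le e^{\eta/2}$, and then $q$ with $4c_r\le e^{q\eta/2}$.

For $\epsilon_0\le1$, let $K(\gamma)$ be the least $K\ge1$ such that $\|D^i\gamma\|_\infty\le\epsilon_0K^i$ for $1\le i\le r$. Then $\kappa\le K\le\kappa/\epsilon_0$. Extend $\varphi^j$ to a neighborhood of $M$ by composing with the nearest-point projection. For $j\le q$ and $K=K(\gamma)$, Faà di Bruno's formula gives
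$$\|D^i(\varphi^j\gamma)\|_\infty\le\big(L^q\epsilon_0+C(q,r)\epsilon_0^2\big)K^i\le2L^q\epsilon_0K^i,$$
provided $\epsilon_0$ is small. Thus $K(\varphi^j\gamma)\le2L^qK$.

If also $\operatorname{diam}\varphi^q\gamma<\epsilon_0$, apply (1.4) on the subintervals of length $1/K'$, where $K'=(2L^q)^{1/r}K$. This gives $\|D^i(\varphi^q\gamma)\|_\infty\le2c_r\epsilon_0K'^i$. Hence
$$K(\varphi^q\gamma)\le4c_rL^{q/r}K\le e^{q\eta}K.$$
Iterating in steps of length $q$ gives $\kappa(\varphi^n\gamma)\le\epsilon_0^{-1}(2L^q)^{b+1}e^{\eta n}\kappa(\gamma)$. ∎

A short passage through the horseshoe reduces the complexity and removes the points of low speed.

**Lemma 1.8.** *There are $A_0,\eta_0>0$, depending only on $\varphi$ and the objects of Lemma 1.4, such that the following holds. Let $\eta\le\eta_0$, then take $r$ large, and then $K$ large. For every horizontal curve $\gamma:J\to R$ with $\kappa(\gamma)\le K$, there are an interval $J'\subset J$ and a time $0\le t\le A_0\log K$ such that $\tilde\gamma=\varphi^t\gamma|_{J'}$ is horizontal and*
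$$|J'|\ge K^{-A_0}|J|,\qquad\kappa(\tilde\gamma)\le K^{1/4},\qquad|J'|\min|\tilde\gamma'|\ge K^{-A_0}.$$

*Proof.* Assume $J=[0,1]$ and $\Lambda^{1/(r-1)}\le2^{1/4}$. Choose $l$ with $K^4\le2^l<2K^4$. The sets
$$V_w=\bigcap_{0\le j<l}g^{-j}V_{w_j},\qquad w\in\{0,1\}^l,$$
are at mutual distance at least $\Lambda^{-l}$. By Lemma 1.4(1), there are disjoint intervals $J_w$ such that $\gamma(J_w)\subset V_w$ and $g^l\gamma|_{J_w}$ is horizontal.

Put $\zeta=\Lambda^{-l}/4$, and call a parameter *slow* if $|\gamma'|\le\zeta$ there. Divide $J$ into
$$N=\big\lceil(K^r/\zeta)^{1/(r-1)}\big\rceil\le8\cdot2^{3l/4}$$
equal intervals. On each of them, $\gamma'$ is within $\zeta$ of a Taylor polynomial $P$ of degree at most $r-2$. The set $\{|P|\le2\zeta\}$ contains the slow parameters and has at most $r$ components. On each component $|\gamma'|\le3\zeta<\Lambda^{-l}$, so its image meets at most one $V_w$. Hence, for large $K$, at most $rN\le2^{l-1}$ of the intervals $J_w$ contain a slow parameter.

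Let $J'$ be the shortest of the other intervals, and let $t=\tau l$. Then $|J'|\le2^{1-l}\le1/K$, so $\kappa(\gamma|_{J'})=1$ by (1.3). By Lemma 1.4(2), the number of $j\le t$ with $\operatorname{diam}\varphi^j\gamma(J')\ge\epsilon_0$ is bounded independently of $K$ and $\gamma$. Lemma 1.7 gives
$$\kappa(\tilde\gamma)\le Ce^{\eta\tau l}\le K^{1/4}$$
for $\eta\le\eta_0=1/(48\tau)$ and $K$ large.

Since $\tilde\gamma$ is horizontal, $\Lambda^lK|J'|\ge\Lambda^{-1}$. Also $|\tilde\gamma'|\ge\Lambda^{-l}\zeta$. These two bounds give the remaining inequalities, with $A_0$ depending only on $\Lambda$ and $\tau$. ∎

## 2. Fluctuation Principle for Area

### 2.1 LDP for empirical measures

For a class $\mathcal H$, consider the convex set
$$\mathcal P_{\mathcal H}=\{Q\in\mathcal P_\varphi(M):Q(\mathcal T(\mathcal H))=1\}.$$

**Theorem 2.1.** *For every class $\mathcal H$, the local LDP holds at each point of $\mathcal P_{\mathcal H}$, and $\mathbb I$ is convex on $\mathcal P_{\mathcal H}$.*

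The proof is in Section 3, where we also show that $\overline{\mathbb I}\le\mathbb I$ everywhere (Proposition 3.1).

*Proof of the large deviation part of Theorem A.* Let $Q$ be ergodic. If $\lambda^-<0<\lambda^+$ and $Q$ is not periodic, apply Lemma 1.2 and Theorem 2.1.

If $\lambda^+\le0$ or $\lambda^-\ge0$, then $h(Q)=0$ by Ruelle's inequality for $\varphi$ or $\varphi^{-1}$. Hence $\Delta(Q)=\max(0,-\langle\sigma,Q\rangle)$. By (1.1), Proposition 3.1 and (0.1),
$$\Delta(Q)\le\underline{\mathbb I}(Q)\le\overline{\mathbb I}(Q)\le\mathbb I(Q)\le\Delta(Q).$$

The assertion about transitive maps follows from Lemma 1.2, the uniqueness in Lemma 1.3, and Theorem 2.1. ∎

*Proof of the large deviation part of Theorem B.* The topological entropy is positive, since otherwise $\mathcal N=M$. Lemma 1.3 and (N) give $\mathcal P_{\mathcal H}=\mathcal P_\varphi(M)$. So the local LDP holds at all invariant measures. At a non-invariant measure all three rates are infinite, because $d_1(\mu_n^x,\varphi_*\mu_n^x)\le1/n$. Since $\mathcal P(M)$ is compact, the LDP follows from [DZ, Theorem 4.1.11].

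The function $\mathbb I$ is lower semicontinuous, convex by Theorem 2.1, and at most $2\log L$ on ergodic measures. It therefore obeys the same bound on their closed convex hull $\mathcal P_\varphi(M)$. ∎

**Remark 2.2.** The last proof uses only that $\mathcal P_{\mathcal H}=\mathcal P_\varphi(M)$ for some class. This holds in Example 0.2. Indeed, transitivity excludes sinks and sources and allows at most one class. Non-atomic ergodic measures are covered by Lemma 1.2. By the inclination lemma, a saddle with transverse homoclinic points on all four branches lies in arbitrarily small discs of the kind used in that lemma's proof, so it is trapped too.

### 2.2 Fluctuation Theorem and Fluctuation Relations

We now complete the proofs of Theorems A and B. A reversal preserves entropy and exchanges $\chi^+$ and $\chi^-$. Hence, for ergodic $Q$,
$$\Delta(\widehat Q)=\chi^-(Q)-h(Q)=\Delta(Q)+\langle\sigma,Q\rangle.$$
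The map $Q\mapsto\widehat Q$ is a homeomorphism of $\mathcal P(M)$ preserving $\mathcal E_\varphi(M)$, and $\langle\sigma,\cdot\rangle$ is continuous. Taking envelopes as in (0.1) gives (0.2).

In the setting of Theorem B, the contraction principle gives the LDP for $n^{-1}S_n\sigma$. Varadhan's lemma gives
$$e(\alpha)=\sup_Q\big(-\alpha\langle\sigma,Q\rangle-\mathbb I(Q)\big).$$
By (0.1), this equals the supremum of $-\alpha\langle\sigma,Q\rangle-\Delta(Q)$ over ergodic $Q$, which is (0.3). In the reversible case, (0.3) is symmetric under $\alpha\mapsto1-\alpha$. Finally, $\langle\sigma,\widehat Q\rangle=-\langle\sigma,Q\rangle$ for invariant $Q$, so (0.2) gives $I(-s)=I(s)+s$. ∎

## 3. Large Deviation Principles

### 3.1 LD lower bound

The following bound is essentially due to Young [You]. We include a short proof for surfaces.

**Proposition 3.1.** *We have $\overline{\mathbb I}\le\mathbb I$ on $\mathcal P(M)$.*

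*Proof.* Let $Q$ be ergodic and $\eta>0$. It suffices to show that, for all small $\epsilon$ and then all large $n$,
$$m\{\mu_n^\cdot\in B(Q,3\epsilon)\}\ge e^{-n(\Delta(Q)+4\eta)}.$$

Put $\lambda=\max(\lambda^+(Q),0)$. Choose $q$ so that $F=q^{-1}\log^+\|D\varphi^q\|$ satisfies $\langle F,Q\rangle<\lambda+\eta$. Cut an orbit into blocks of length $q$ in the $q$ possible ways and average. This gives
$$\log\|D\varphi^j(y)\|\le S_nF(y)+2q\log L\qquad(j\le n).$$
So for small $\epsilon$ and large $n$, we have $\|D\varphi^j(y)\|\le e^{n(\lambda+\eta)}$ whenever $\mu_n^y\in B(Q,3\epsilon)$. Following a geodesic from $x$ until it first leaves $B_n(x,\epsilon)$, we obtain
$$\mu_n^x\in B(Q,2\epsilon),\quad d(x,y)<\epsilon e^{-n(\lambda+\eta)}\quad\Longrightarrow\quad y\in B_n(x,\epsilon).\tag{3.1}$$

If $\lambda^+\le0$, then (3.1) at one generic point gives area at least $e^{-3\eta n}$. If $\lambda^-\ge0$, apply this to $\varphi^{-1}$, and then use the equality in (1.1) and $\Delta(Q)=-\langle\sigma,Q\rangle$.

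Suppose $\lambda^-<0<\lambda^+$. By the ergodic theorem, the Brin–Katok formula [BK] and the stable manifold theorem, for small $\epsilon$ there are a set $G$ with $Q(G)>0$ and numbers $\delta,n_0$ such that, for $x\in G$ and $n\ge n_0$:

- $\mu_n^x\in B(Q,\epsilon)$ and $Q(B_n(x,4\epsilon))\le e^{-n(h(Q)-\eta)}$;
- $x$ lies on an arc of diameter $\delta$ whose forward iterates all have diameter less than $\epsilon$.

A maximal $(n,4\epsilon)$-separated subset of $G$ has at least $Q(G)e^{n(h(Q)-\eta)}$ points. The corresponding balls $B_n(x,2\epsilon)$ are disjoint and lie in $\{\mu_n^\cdot\in B(Q,3\epsilon)\}$. Applying (3.1) along the arc shows that each has area at least $c\,\delta\epsilon e^{-n(\lambda+\eta)}$, with $c>0$ depending only on $M$. Summing gives the bound. ∎

### 3.2 From area to curves

Fix a class $\mathcal H$ and the objects of Lemma 1.4. Fix a small $\eta$, and then $r$, $\epsilon_0$, $C_0$ as in Lemmas 1.7 and 1.8.

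Below, $A$ denotes constants depending only on $\varphi$ and the objects of Lemma 1.4, and we take $\eta$ so small that $A\eta\le1$. The letter $C$ denotes constants that may also depend on $\eta$, $r$, $k$ and the measures considered, but not on $n$ or on the curve.

Call a curve $\gamma:J\to R$ *$n$-standard* if it is horizontal, avoids $\Gamma^u$, and satisfies
$$\kappa(\gamma)\le e^{\eta n},\qquad|J|\min|\gamma'|\ge e^{-4A_0\eta n}.$$

**Proposition 3.2.** *Let $Q\in\mathcal P_{\mathcal H}$. There is an open neighborhood $\mathcal V\subset B(Q,\eta)$ of $Q$ such that the following holds for all large $k$ and then all large $n$. For every $n$-standard curve $\gamma:J_0\to R$, there are finitely many intervals $J_i\subset J_0$ with disjoint interiors, and times $N_i\in[n,(1+A\eta)n]$, such that:*

1. *$\varphi^{N_i}\gamma|_{J_i}$ is $n$-standard;*
2. *$\mu_{N_i}^y\in B(Q,A\eta)$ for all $y\in\gamma(J_i)$;*
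3. *$\sum_i|J_i|\ge e^{-A\eta n}\,m\{\mu_n^\cdot\in\mathcal V\}\,|J_0|$.*

*Proof.* Assume $J_0=[0,1]$. Put $\epsilon=\min(\epsilon_0,\eta)$ and choose $0<\alpha\le\eta$ with $C_0^\alpha\le e^\eta$. Take $\Omega$ and $k$ from Lemma 1.6, and $T$ from Lemma 1.4(4). Set
$$\mathcal V=\{Q'\in B(Q,\eta):Q'(\Omega)>1-\alpha\},\qquad E=\{x:\mu_n^x\in\mathcal V\}.$$

**Step 1: curves at time $n$.** The complement of $\Gamma^s$ is connected and contains open subarcs of $\Gamma_1^u$ and $\Gamma_2^u$. So every $x\in M$ is an interior point of an embedded smooth arc such that:

- the arc meets $\Gamma^s$ at most at $x$, and then transversally;
- each of its two halves crosses both $\Gamma_1^u$ and $\Gamma_2^u$ transversally.

Thicken these arcs and use compactness. We get finitely many smooth embeddings $\Psi:[0,1]^2\to M$, independent of $n$, whose images cover $M$. Each curve $\ell_v=\Psi(\cdot,v)$ meets $\Gamma^s$ at most once, and each component of $\ell_v\setminus\Gamma^s$ meets both $\Gamma_1^u$ and $\Gamma_2^u$. Choose $\Psi$ with
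$$m\big(E\cap\varphi^{-n}\Psi([0,1]^2)\big)\ge C^{-1}m(E).\tag{3.2}$$

**Step 2: pulling back.** For each $v$, apply Lemma 1.5 for $\varphi^{-1}$ to the closures of the components of $\ell_v\setminus\Gamma^s$. This divides $[0,1]$ into intervals $Y$. Call $Y$ *active* if the curve $\beta=\varphi^{-n}\ell_v|_Y$ contains a point of $E$.

Let $Y$ be active. For $0\le j\le n$, the set $\varphi^j\beta$ is a $3$-chain. By Lemma 1.6, its diameter is less than $\epsilon$ for all but at most $\alpha n$ values of $j<n$. Since $\kappa(\ell_v|_Y)\le C$, Lemma 1.7 for $\varphi^{-1}$ and the Lipschitz continuity of $\sigma$ give
$$|\beta'|\le Ce^{2\eta n}/|Y|,\qquad|S_n\sigma(z)-S_n\sigma(z')|\le A\eta n\quad(z,z'\in\beta).\tag{3.3}$$

The curve $\beta$ meets $\Gamma_1^u$ and $\Gamma_2^u$, and avoids $\Gamma^s$ except possibly at its endpoints. By Lemma 1.4(4), some $\varphi^{-t}\beta$ with $0\le t\le T$ has a vertical subpath, which must meet $\gamma$. So for each $v$ and each active $Y$, we can choose $(t,s)$ with
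$$\varphi^t\gamma(s)\in\beta.\tag{3.4}$$

By Lemma 1.4(3), $\gamma$ meets $\Gamma_1^s$ and $\Gamma_2^s$. Divide its domain as in Lemma 1.5. Call an interval of this division *active* if it contains one of the chosen parameters $s$. Let $J^*$ be the union of these active intervals.

**Step 3: the length of $J^*$.** Wherever it makes sense, write
$$\varphi^{n+t}\gamma(s)=\Psi\big(u_t(s),v_t(s)\big).$$
With $H=\varphi^{-n-t}\Psi$, we have $\gamma'=u_t'\,\partial_uH+v_t'\,\partial_vH$. Taking the exterior product with $\partial_uH$ gives
$$|v_t'|\,|\det DH|\le|\gamma'|\,|\partial_uH|.$$
At a pair $(t,s)$ satisfying (3.4), we have
$$|\gamma'|\le e^{\eta n},\qquad|\partial_uH|\le Ce^{2\eta n}/|Y|,\qquad|\det DH|\ge C^{-1}e^{S_n\sigma(\varphi^t\gamma(s))}.$$
Together with (3.3), these bounds give
$$\frac1{|v_t'(s)|}\ge C^{-1}e^{-A\eta n}\int_Ye^{S_n\sigma(\beta(u))}\,du .$$
For fixed $v$, a pair $(t,s)$ is chosen for at most two intervals $Y$. Summing over the active $Y$, we obtain
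$$\sum_{t=0}^T\ \sum_{s\in J^*:\,v_t(s)=v}\frac1{|v_t'(s)|}\ge C^{-1}e^{-A\eta n}\int_0^1\big(\mathbf 1_Ee^{S_n\sigma}\big)\big(\varphi^{-n}\Psi(u,v)\big)\,du .$$

Now integrate in $v$. The critical values of $v_t$ form a null set. By the one-dimensional change of variables formula, the integral of the left side is therefore at most $(T+1)|J^*|$. On the right we use (1.1) and (3.2). The result is
$$|J^*|\ge C^{-1}e^{-A\eta n}m(E).\tag{3.5}$$

**Step 4: pushing forward.** Let $J$ be an active interval of $\gamma$. Take the corresponding $t$ and $\beta$ from (3.4), and a point $x\in E\cap\beta$. For $t\le j\le n$, the set
$$\varphi^j\gamma(J)\cup\varphi^{j-t}\beta$$
is a $6$-chain containing $\varphi^{j-t}x$. By Lemma 1.6, for all but at most $\alpha n+T+1$ values of $j\in[0,n]$, the set $\varphi^j\gamma(J)$ has diameter less than $\epsilon$ and lies within $\epsilon$ of $\varphi^{j-t}x$. In particular, $\mu_n^y\in B(Q,4\eta)$ for all $y\in\gamma(J)$ when $n$ is large.

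The curve $\varphi^n\gamma|_J$ meets $\Gamma_1^s$ and $\Gamma_2^s$ and avoids $\Gamma^u$. By Lemma 1.4(4), there are $t'\le T$ and $J'\subset J$ such that $\varphi^{n+t'}\gamma|_{J'}$ is horizontal. Lemma 1.7 gives
$$\kappa(\varphi^{n+t'}\gamma|_J)\le Ce^{3\eta n}\le K:=e^{4\eta n}.$$
By (1.3), the restriction to $J'$ has complexity at most $K$, and $|J'|\ge|J|/(\Lambda K)$.

Apply Lemma 1.8 to this restriction. It yields an interval $J_i\subset J$ with $|J_i|\ge e^{-A\eta n}|J|$ and a total time $N_i\le n+T+4A_0\eta n$. The curve $\varphi^{N_i}\gamma|_{J_i}$ still avoids $\Gamma^u$, so it is $n$-standard. This proves (1). Assertion (2) follows from $N_i-n\le A\eta n$, and (3) follows from (3.5). ∎

### 3.3 From curves to ergodic measures

**Proposition 3.3.** *Let $Q_1,Q_2\in\mathcal P_{\mathcal H}$, with neighborhoods $\mathcal V_1,\mathcal V_2$ given by Proposition 3.2. Put*
$$\bar Q=\tfrac12(Q_1+Q_2),\qquad a_n=m\{\mu_n^\cdot\in\mathcal V_1\}\,m\{\mu_n^\cdot\in\mathcal V_2\}.$$
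*If $n$ is large and $a_n>0$, there is an ergodic measure $Q'$ with*
$$d_1(Q',\bar Q)\le A\eta,\qquad\Delta(Q')\le-\frac{\log a_n}{2n}+A\eta.$$

*Proof.* Take $k$ large enough for both measures. Then fix $n$ so large that Proposition 3.2 applies to both, and that the curve $\gamma:[0,1]\to W^u(O_3)$ of Lemma 1.4(3) is $n$-standard.

**Step 1: repeating the fluctuation.** Starting from $\gamma$, apply Proposition 3.2 repeatedly, alternating between $Q_1$ and $Q_2$. This produces nested generations of intervals $J$, with cumulative times $N(J)$, such that $\varphi^{N(J)}\gamma|_J$ is $n$-standard. Thus, with $\Theta=e^{A\eta n}$,
$$\Theta^{-1}\le|J|\,|(\varphi^{N(J)}\gamma)'|\le\Theta\quad\text{on }J.\tag{3.6}$$

Generation $2j$ has total length at least $(e^{-A\eta n}a_n)^j$, and its times lie in $[2jn,4jn]$. It therefore has a subfamily $\mathcal J_j$ with a common time $N_j$ and
$$\sum_{J\in\mathcal J_j}|J|\ge\frac{(e^{-A\eta n}a_n)^j}{4jn}.\tag{3.7}$$
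Since $a_n>0$, every interval has a child. Choose $s_J\in J$ lying in an infinite nested sequence of descendants of $J$, and put $x_J=\gamma(s_J)$.

**Step 2: an invariant set.** Let $\tilde\varphi$ be the action of $\varphi$ on the projective tangent bundle, and let $\rho(x,\ell)=\log\|D\varphi(x)|_\ell\|$. Let $\tilde x_J$ be the tangent line to $\gamma$ at $s_J$. By (3.6),
$$e^{-S_{N(J)}\rho(\tilde x_J)}\ge\Theta^{-2}|J|.\tag{3.8}$$

Along a nested sequence the lengths decrease. So (3.6) also shows that, along the orbit of $\tilde x_J$, the sum of $\rho$ between any two times of the construction is at least $-2\log\Theta$. Moreover, the empirical measure over two consecutive generations is within $A\eta$ of $\bar Q$. Each generation lasts at most $2n$ steps. Hence every $\tilde x_J$ belongs to the set $X$ of points $\tilde x=(x,\ell)$ such that, for all $0\le a<b$,
$$\sum_{a\le i<b}\rho(\tilde\varphi^i\tilde x)\ge-2\log\Theta-4n\log L,\qquad d_1\big(\mu_{b-a}^{\varphi^ax},\bar Q\big)\le A\eta+\frac{8n}{b-a}.$$
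The set $X$ is compact and forward invariant.

**Step 3: its pressure.** Take $\delta\le1$ as in (1.2), and put $\xi=\delta/(2\Theta L^{2n})$. For $J\in\mathcal J_j$, let $J^\circ\subset J$ be an interval of length $\xi|J|$ containing $s_J$.

Applying (3.6) to $J$ and its ancestors gives $|(\varphi^i\gamma)'|\le\Theta L^{2n}/|J|$ on $J$ for all $i\le N_j$. Hence $\gamma(J^\circ)\subset B_{N_j}(x_J,\delta)$. On the other hand, $\varphi^{N_j}\gamma|_{J^\circ}$ has length at least $\xi/\Theta$. By (1.2), any ball $B_{N_j}(x,\delta)$ therefore contains $x_J$ for at most $C'e^{\eta N_j}$ intervals $J\in\mathcal J_j$, where $C'$ is independent of $j$.

Select the points greedily, in decreasing order of $|J|$. This gives an $(N_j,\delta)$-separated set whose intervals account for at least a fraction $e^{-\eta N_j}/C'$ of the sum in (3.7). Let $j\to\infty$, and use (3.8), $a_n\le1$ and $N_j\ge2jn$. We find that the topological pressure of $-\rho$ on $X$ is at least $(2n)^{-1}\log a_n-A\eta$.

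**Step 4: the measure.** By the variational principle, $X$ carries an ergodic measure $\tilde Q$ with
$$\langle\rho,\tilde Q\rangle-h(\tilde Q)\le-\frac{\log a_n}{2n}+A\eta.\tag{3.9}$$
Its projection $Q'$ to $M$ is ergodic, and $d_1(Q',\bar Q)\le A\eta$ by the definition of $X$. The fiber maps are circle homeomorphisms and contribute no entropy, so $h(Q')=h(\tilde Q)$ by [LW]. By Oseledets' theorem, $\langle\rho,\tilde Q\rangle$ is a Lyapunov exponent of $Q'$. It is non-negative, again by the definition of $X$.

If $\lambda^-(Q')<0$, this exponent equals $\lambda^+(Q')=\chi^+(Q')$, and (3.9) is the required bound.

If $\lambda^-(Q')\ge0$, then $\Delta(Q')=-\langle\sigma,Q'\rangle\le-\langle\sigma,\bar Q\rangle+A\eta$. Since (1.1) gives $a_n\le e^{2n(\langle\sigma,\bar Q\rangle+A\eta)}$, the bound holds in this case too. ∎

### 3.4 LD upper bound and convexity

*Proof of Theorem 2.1.* Let $Q\in\mathcal P_{\mathcal H}$. By Proposition 3.1, it is enough to prove $\mathbb I(Q)\le\underline{\mathbb I}(Q)$, and we may assume that the right side is finite.

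Apply Proposition 3.3 with $Q_1=Q_2=Q$ and $\mathcal V_1=\mathcal V_2$. There are arbitrarily large $n$ with $-(2n)^{-1}\log a_n\le\underline{\mathbb I}(Q)+\eta$. We thus obtain an ergodic $Q'$ with
$$d_1(Q',Q)\le A\eta,\qquad\Delta(Q')\le\underline{\mathbb I}(Q)+A\eta.$$
Since $A$ does not depend on $\eta$, letting $\eta\to0$ gives $\mathbb I(Q)\le\underline{\mathbb I}(Q)$.

Now let $Q_1,Q_2\in\mathcal P_{\mathcal H}$ have finite rates. By Proposition 3.1,
$$\limsup_{n\to\infty}\frac{-\log a_n}{2n}\le\frac{\mathbb I(Q_1)+\mathbb I(Q_2)}2 .$$
Applying Proposition 3.3 and letting $\eta\to0$, we see that $\mathbb I(\bar Q)$ obeys the same bound. Thus $\mathbb I$ is midpoint convex on $\mathcal P_{\mathcal H}$. Being lower semicontinuous, it is convex there. ∎

## 4. The Role of the Hypotheses

**Example 4.1 (A tangency destroys the weak Gibbs property).** Let $p,q$ be saddles, taken fixed for simplicity, with $W^u(p)$ tangent to $W^s(q)$ at $z$. Let $a,b\to\infty$ so that $w=e^{a\lambda^-(p)}$ is comparable to $e^{-b\lambda^+(q)}$.

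Points near $z$ that lie within $w^{1+o(1)}$ of both manifolds follow $z$ for $a$ steps backward and $b$ steps forward. Because of the tangency, they fill an area at least $w^{3/2+o(1)}$. Pulling back by $\varphi^a$ gives
$$m\big(B_{a+b}(\varphi^{-a}z,\epsilon)\big)\ge w^{-1/2+o(1)}\,e^{-a\lambda^+(p)-b\lambda^+(q)}.$$

Suppose $m$ were weak Gibbs for an asymptotically additive potential in the sense of [CJPS]. The Bowen balls at $p$ and $q$ would force the normalized potential to have means $-\lambda^+(p)$ and $-\lambda^+(q)$ at these points. This excludes the exponentially large factor $w^{-1/2}$, a contradiction.

The same estimate shows that
$$\underline{\mathbb I}\big(t\delta_p+(1-t)\delta_q\big)<t\lambda^+(p)+(1-t)\lambda^+(q)$$
for $t=\lim a/(a+b)$. So the affine rate function of the Anosov theory is also incorrect in this situation.

**Example 4.2 (Periodic saddles and higher dimension).** Consider the classical flow on the sphere with three sources and an attracting figure-eight formed by the separatrices of a saddle $p$. Its time-one map has exactly four ergodic measures, and $\mu_n^x\to\delta_p$ almost everywhere. Hence $\overline{\mathbb I}(\delta_p)=0$, whereas $\mathbb I(\delta_p)=\lambda^+(p)>0$.

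Now take the product of this map with a hyperbolic automorphism of $\mathbb T^2$. The measure $\delta_p\times\mathrm{Leb}$ is ergodic and hyperbolic, has positive entropy, and attracts almost every point. Every nearby ergodic measure has first marginal $\delta_p$, so its Ruelle defect is at least $\lambda^+(p)$. Thus Theorem A fails in dimension four.

**Example 4.3 (A transitive map with no LDP).** Let $X_0$ be a constant vector field of irrational slope on $\mathbb T^2$. Take a flow box with coordinates $(x,y)$ in which $X_0=\partial_x$. Choose a smooth function $f\ge0$ that vanishes exactly on $[-3,3]\times\{0\}$ and satisfies
$$f(x,y)=\frac{e^{-1/|y|}}{1+x^2\sin^2(1/y)}\qquad(|x|\le3,\ 0<|y|\le y_0).$$
The flow of $fX_0$ is transitive, so by [OU] its time-$t$ map $\varphi$ is transitive for some $t>0$. Let $Q$ be the uniform measure on $[-1,1]\times\{0\}$.

At height $y=1/(j\pi)$, an orbit crosses $[-1,1]$ at constant speed. This gives $n_j\to\infty$ and points $z_j$ with $\mu_{n_j}^{z_j}\to Q$. Bowen balls of radius $\epsilon$ contain balls of radius $\epsilon L^{-n}$, so $\underline{\mathbb I}(Q)\le2\log L$.

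Conversely, suppose $\mu_n^{z_n}\to Q$ along some sequence of integers $n$. The corresponding flow segments spend time $o(n)$ outside $G=\{|x|<2,\ |y|<y_0\}$. In one passage through $\{|x|\le3,\ |y|\le y_0\}$, the time spent in $G$ is at most four times the time needed to cross either region $2\le\pm x\le3$. If a segment is not contained in a single passage, then each of its visits to $G$ comes with a complete crossing of one of these regions. Its total time in $G$ would then be $o(n)$, which is impossible.

So for large $n$, the segment lies in one passage, at a height $y_n\ne0$. Convergence to $Q$ forces its $x$-range to tend to $[-1,1]$, and forces $\sin(1/y_n)\to0$. Hence $nt=(2+o(1))e^{1/|y_n|}$, and so $\sin\log(nt/2)\to0$.

There are arbitrarily large $n$ with $\sin\log(nt/2)>1/2$. For these $n$, the set $\{\mu_n^\cdot\in\mathcal V\}$ is therefore eventually empty for some neighborhood $\mathcal V$ of $Q$. Thus $\overline{\mathbb I}(Q)=\infty>\underline{\mathbb I}(Q)$, and no LDP holds.

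## Frequently used notation

| Symbol | Meaning |
|---|---|
| $m$, $\sigma$, $\mu_n^x$ | area, phase space contraction rate, empirical measure |
| $\Delta$, $\mathbb I$ | Ruelle defect and its envelope (0.1) |
| $\underline{\mathbb I}$, $\overline{\mathbb I}$ | lower and upper local rates |
| $\mathcal N$ | union of the nondegenerate continua of zero entropy |
| $\mathcal T(\mathcal H)$, $\mathcal P_{\mathcal H}$ | points trapped by a class, and the invariant measures they carry |
| $\Gamma_i^s$, $\Gamma_i^u$ | compact parts of the invariant manifolds of $O_i$ |
| $\kappa$ | complexity of a curve |
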